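\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\bda}{\mathbf{a}}
\newcommand{\prf}{\noindent{\bf Proof.\ }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{The Complexity of Factoring Univariate Polynomials Modulo Prime Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that factoring a univariate polynomial modulo a prime power $p^k$ is NP-hard. For every fixed prime $p$, including $p=2$, it is NP-complete to decide whether a dense monic polynomial is reducible modulo $p^k$, with $k$ given in unary. The problem is treated as a numerical factorization in the $p$-adic metric, and the neighborhood of the data is stratified by ramification. The same point of view yields an algorithm that, in expected polynomial time, either certifies irreducibility modulo $p^k$ or finds a factorization correct to at least $k-6\sqrt{k}$ digits. The exponent $1/2$ is optimal: it is NP-hard to reduce the loss to $k^{1/2-\varepsilon}$ digits.
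\end{abstract}

\section{Introduction}

Univariate factorization is among the most thoroughly studied tasks of computer algebra. It can be carried out in randomized polynomial time over the finite field $\F_p$ and over the $p$-adic field $\Q_p$. The rings $\Z/p^k\Z$ lie between the two, and yet no polynomial-time algorithm has been found for them. Factorization in these rings is not unique, and Hensel lifting gives no guidance when the factors share a divisor modulo $p$. The question, open since the work of von zur Gathen and Hartlieb \cite{GH} in the 1990s, is this: can a nontrivial factor of $f$ modulo $p^k$ be found, or shown not to exist, in time polynomial in $\deg f$ and $k\log p$?

We take our view of the input as inexact data from the geometric method that Zeng \cite{Zeng} developed for the numerical greatest common divisor (GCD) of complex polynomials. That method replaces a problem with inexact data by the exact problem for nearby data. The nearby data fall into strata, and the informative stratum is the one of highest codimension within the tolerance. A Sylvester matrix identifies that stratum tentatively, and a second stage moves onto it.

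A polynomial modulo $p^k$ is an inexact $p$-adic polynomial with tolerance $p^{-k}$, so the same view makes sense here. We obtain an algorithm, also in two stages, that loses at most $6\sqrt{k}$ of the $k$ digits. We then examine the digits that are lost. We construct neighborhoods in which every stratum but the deepest consists of irreducible polynomials, while the deepest contains a reducible polynomial exactly when a given Boolean formula is satisfiable. The answer to the question is therefore negative for every prime $p$, unless $\mathrm{NP}=\mathrm{RP}$. It stays negative if a loss of $k^{1/2-\varepsilon}$ digits is tolerated.

Earlier algorithms cover special ranges of the parameters. When $k$ exceeds the valuation of the discriminant, all factorizations can be described efficiently \cite{CL,GH}. Small exponents were studied by S\u{a}l\u{a}gean \cite{Sal} and Sircana \cite{Sir}, and Dwivedi, Mittal and Saxena \cite{DMS4} gave a randomized polynomial-time algorithm for $k\le4$. Factors of constant degree can be found when $k$ is constant \cite{CDS}. For general $k$ one can find roots \cite{BLQ} and count the factors that stay irreducible modulo $p$ \cite{DMS}. We know of no earlier NP-hardness result for the problem. Hardness results for sparse polynomials, such as the recent one in \cite{CGHN}, concern an encoding in which the degree may be exponentially large. Our polynomials are dense.

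Several ingredients are borrowed. The material of \S\ref{s:geo} belongs to the theory of key polynomials of MacLane \cite{Mac} and Okutsu \cite{Oku}, in the form given by minimal pairs \cite{APZ}; we include short proofs. The upper bound in Lemma~\ref{l:syl} is known \cite{BNS}. The encoding in \S\ref{s:ff} is a polynomial analogue of the one used by Manders and Adleman \cite{MA} for quadratic congruences. The passage to characteristic $p$ in Lemma~\ref{l:outer} follows Krasner and Deligne \cite{Del}. To our knowledge, the Reducibility Distance Theorem, the Approximate Factorization Theorem, the Stratification Theorem and the Factorization Hardness Theorem are new.

\section{Difficulties of factoring modulo a prime power}

The polynomials $x^2$ and $x^2+p$ agree modulo $p$. Modulo $p^2$ the second is irreducible, whereas the first equals $(x-ap)(x+ap)$ for every $a$. In general, to show that $f$ is irreducible modulo $p^k$ one must account for every perturbation of size $p^{-k}$. Ramification makes this possible.

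\begin{example}\label{ex1}\rm
Let $f=(x^2-p^7)^3-p^{20}x$. Modulo $p^{21}$ it is divisible by $x$. Now let $\gamma$ be a root of $f-p^{22}u$, where $u\in\Z_p[x]$ has degree below $6$, and let $v$ be the $p$-adic valuation. Then
\[ (\gamma^2-p^7)^3=p^{20}\gamma+p^{22}u(\gamma). \]
The right side has valuation at least $20$, so $v(\gamma)\ge10/3$. Hence it has valuation at least $22$, and $v(\gamma)=7/2$. Its valuation is then $22$, $23$ or $47/2$. In each case $v(\gamma^2-p^7)$ has a denominator divisible by $3$. Thus $\Q_p(\gamma)$ has ramification index $6$, and $f$ is irreducible modulo $p^{22}$. \qed
\end{example}

In this example the leading term of the perturbation decides the matter. If the cube is replaced by a $p$-th power, a leading term can sometimes be absorbed, since every element of a finite field of characteristic $p$ is a $p$-th power. The absorbed term is then a free parameter, and it affects the next term nonlinearly. This is the source of the hardness.

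\section{Preliminaries}

The valuation $v$ on $\overline{\Q}_p$ is normalized by $v(p)=1$. Conjugate numbers have equal valuations, and a number is {\em integral} if its valuation is nonnegative. For monic polynomials $f$ and $g$, the determinant $\Res(f,g)$ of the Sylvester matrix satisfies
\begin{equation}\label{res}
v(\Res(f,g))=\sum_{f(\alpha)=0}v(g(\alpha))=\sum_{g(\beta)=0}v(f(\beta)),
\end{equation}
with roots counted by multiplicity.

We use the basic theory of local fields \cite{Ser}. The degree of a finite extension is its ramification index times its residue degree. If $L/\Q_p$ has ring of integers $\cO_L$, uniformizer $\varpi$, ramification index $e_L$ and residue field $\F_L$, then
\begin{equation}\label{close}
\cO_L/p\cO_L\;\cong\;\F_L[[\varpi]]/(\varpi^{e_L}),
\end{equation}
where $\varpi$ is an indeterminate on the right. The valuation of $L$ with value group $\Z$ is written $\ord$.

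Three results on computation are quoted.
\begin{itemize}
\item[(A)] Given a monic $f\in\Z[x]$, a prime $p$ and an integer $k$, the irreducible factors of $f$ over $\Q_p$ can be computed modulo $p^k$ in expected time polynomial in $k$, $\log p$ and the size of $f$ \cite{CG}. (Repeated factors are first separated over $\Q$.)
\item[(B)] Given a monic irreducible $f\in\Z[x]$ with root $\alpha$, and a prime $p$, one can compute in polynomial time an order of $\Q(\alpha)$ that contains $\alpha$ and is maximal at $p$, together with the radical of the ideal generated by $p$ \cite{BL}.
\item[(C)] {\sc Positive one-in-three sat} is NP-complete \cite[problem LO4]{GJ}. An instance is a list of triples of Boolean variables. It is satisfiable if some assignment makes exactly one variable true in each triple.
\end{itemize}

\section{The notion of numerical reducibility}

Let $\cO$ be $\Z_p$ or the ring of integers of a finite unramified extension of $\Q_p$.

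\begin{defn}
A monic $f\in\cO[x]$ of degree $n\ge2$ is {\em reducible modulo $p^k$} if $f\equiv gh \pmod{p^k}$ for monic nonconstant $g,h\in\cO[x]$ whose degrees add up to $n$. The supremum of such integers $k\ge0$ is denoted by $\kappa_\cO(f)$, or by $\kappa(f)$ if $\cO=\Z_p$.
\end{defn}

Requiring monic factors is no restriction, since a polynomial over $\cO/p^k$ that is nonzero modulo $p$ is a unit times a monic polynomial \cite[Ch.~XIII]{McD}.

\begin{prob}[Factoring modulo a prime power]\label{prob}
Given a dense monic $f\in\Z[x]$, a prime $p$, and $k$ in unary, decide whether $f$ is reducible modulo $p^k$, and if so find a factorization.
\end{prob}

By Gauss's lemma, $f$ is reducible modulo $p^k$ if and only if some polynomial
\begin{equation}\label{ball}
f-p^ku,\qquad u\in\cO[x],\quad \deg u<n,
\end{equation}
is reducible over the fraction field of $\cO$. This is backward nearness in the sense of \cite[\S5]{Zeng}, and $p^{-\kappa(f)}$ is the distance from $f$ to the reducible polynomials.

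From here to the end of \S\ref{s:dist}, $f\in\Z_p[x]$ is monic and irreducible of degree $n\ge2$, and $\alpha$ is a root of $f$. The {\em weight} of a monic nonconstant $g\in\Z_p[x]$ is
\[ \wt(g)=\frac{v(\Res(f,g))}{\deg g}=\frac{n\,v(g(\alpha))}{\deg g}. \]
The weight of a product is a weighted mean of the weights of its factors. Multiplication by $\disc f$ carries the integers of $\Q_p(\alpha)$ into $\Z_p[\alpha]$. Therefore
\begin{equation}\label{bound}
v(g(\alpha))<v(\disc f)+1\qquad\mbox{for monic $g$ of degree below $n$.}
\end{equation}
So for $1\le d<n$ there is a largest weight $W_d$ in degree $d$. Put $W_0=0$ and $W=\max_d W_d$. The next lemma is the $p$-adic counterpart of the Sylvester test in \cite[Lemma 7.1]{Zeng}.

\begin{lem}\label{l:syl}
$\kappa(f)\le W$.
\end{lem}

\prf If $f\equiv gh\pmod{p^k}$, then $v(f(\beta))\ge k$ at every root $\beta$ of $g$. By (\ref{res}), $\wt(g)\ge k$. \qed

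As over the complex numbers, passing the test is not sufficient. In Example~\ref{ex1} we have $\kappa(f)=21$, while $x^2-p^7$ has weight $47/2$.

\section{Geometry of the nearby powers}\label{s:geo}

The powers $\phi^{n/m}$ of squarefree monic polynomials of degree $m$ form a manifold of codimension $n-m$. On it, the GCD of a polynomial and its derivative has degree $n-m$. In analogy with the principle of maximum codimension, we choose, among the polynomials of sufficiently large weight, one of least degree. We show that this choice does exhibit $f$ as an approximate power.

For real $r\ge0$ let $D_r=\{\beta: v(\beta-\alpha)\ge r\}$. For a polynomial $a=c\prod(x-\gamma)$ put
\[ v_r(a)=v(c)+\sum_\gamma\min\{r,\,v(\alpha-\gamma)\}. \]
This is the Gauss valuation of the disc $D_r$, and $v_0(a)$ is the least valuation of a coefficient of $a$. For $\beta\in D_r$ we have $v(a(\beta))\ge v_r(a)$, with equality if $a$ has no root in $D_r$. The function $\nu(r)=v_r(f)$ is continuous and increases strictly from $0$ to $\infty$.

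\begin{lem}\label{l:disc}
Let $g\in\Z_p[x]$ be monic and irreducible, with a root $\beta$.
\begin{itemize}
\item[(i)] If $g$ has a root in $D_r$, then $v_r(g)=\nu(r)\deg g/n$.
\item[(ii)] Let $\delta$ be integral, and let $\rho$ be the largest value of $v(\delta'-\beta)$ over the conjugates $\delta'$ of $\delta$. Then $v(g(\delta))=\sum_{g(\beta')=0}\min\{\rho,\,v(\beta-\beta')\}$.
\item[(iii)] $g$ has a root in $D_r$ if and only if $\wt(g)\ge\nu(r)$.
\end{itemize}
\end{lem}

\prf (i) For $0\le s\le r$, let $M_s$ be the number of distinct Galois conjugates of $D_s$. They are disjoint, and they share the roots of $g$ equally. Hence $v_r(g)=\deg g\int_0^r ds/M_s$. The same formula holds for $f$.

(ii) We may assume $v(\delta-\beta)=\rho$. Every root $\beta'$ is conjugate to $\beta$, so $v(\delta-\beta')\le\rho$. The ultrametric inequality now gives $v(\delta-\beta')=\min\{\rho,v(\beta-\beta')\}$.

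(iii) Apply (ii) to $f$ and $\alpha$, with $\delta$ a root of $g$. It gives $\wt(g)=v(f(\delta))=\nu(\rho)$, and $g$ has a root in $D_r$ exactly when $\rho\ge r$. \qed

Call a degree $d$ with $1\le d<n$ {\em critical} if $W_d>W_{d'}$ for all $0\le d'<d$. Let $m_1<\dots<m_J$ be the critical degrees. Let $\phi_i$ be any monic polynomial of degree $m_i$ and weight $w_i=W_{m_i}$. Put $w_0=0$, $m_{J+1}=n$ and $\ell_i=n/m_i$. Then $w_0<\dots<w_J=W$, and every monic nonconstant polynomial of degree below $m_i$ has weight at most $w_{i-1}$.

\begin{lem}\label{l:exp}
For $1\le i\le J$, the degree $m_i$ divides $m_{i+1}$. Write $\phi=\phi_i$, $\ell=\ell_i$ and
\begin{equation}\label{expand}
f=\phi^\ell+\sum_{s<\ell}a_s\phi^s,\qquad \deg a_s<m_i .
\end{equation}
Then $v(a_s(\delta))\ge(1-s/\ell)\,w_i$ for every integral $\delta$ with $v(\phi(\delta))>w_{i-1}/\ell$. In particular this holds for $\delta=\alpha$.
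\end{lem}

\prf Each $\phi_i$ is irreducible, because otherwise a factor of lower degree would have weight at least $w_i$. Define $r^-<r^+$ by $\nu(r^-)=w_{i-1}$ and $\nu(r^+)=w_i$, and let $r^-<r\le r^+$. By Lemma~\ref{l:disc}(iii), $\phi$ has a root $\beta\in D_{r^+}$, and $D_r$ contains no number of degree below $m_i$. So if $a\in\Z_p[x]$ has degree below $m_i$, its values on $D_r$ all have valuation $v_r(a)=v(a(\alpha))$.

Let $g=\sum b_s\phi^s\in\Z_p[x]$ with $\deg b_s<m_i$. Then $v_r(b_0)=v(b_0(\beta))=v(g(\beta))\ge v_r(g)$, and hence $v_r(g-b_0)\ge v_r(g)$. Induction applied to $(g-b_0)/\phi$ gives $v_r(b_s\phi^s)\ge v_r(g)$ for all $s$. Therefore
\[ v_r(g)=\min_s\{v(b_s(\alpha))+s\,v_r(\phi)\}. \]
Take $g=f$, or $g=\phi_{i+1}$ if $i<J$. Either has a root in $D_{r^+}$. Writing $\lambda=v_r(\phi)$, we get from Lemma~\ref{l:disc}(i) that
\[ \frac{\deg g}{m_i}\,\lambda=\min_s\{v(b_s(\alpha))+s\lambda\}\qquad\mbox{for } w_{i-1}/\ell<\lambda\le w_i/\ell . \]
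The right side is piecewise linear with integer slopes, so $m_i$ divides $\deg g$. The case $g=f$, $\lambda=w_i/\ell$ gives $v(a_s(\alpha))\ge(1-s/\ell)w_i$.

Finally let $\delta$ be as in the statement, and let $\rho$ be as in Lemma~\ref{l:disc}(ii) for $\phi$ and $\beta$. If $\rho\le r^-$, then $v(\alpha-\beta)>\rho$, and so $v(\phi(\delta))=v_\rho(\phi)=\nu(\rho)/\ell\le w_{i-1}/\ell$. This is excluded. Hence a conjugate of $\delta$ lies in $D_r$ for $r=\min\{\rho,r^+\}>r^-$, and $v(a_s(\delta))=v(a_s(\alpha))$. \qed

\section{The distance to the reducible polynomials}\label{s:dist}

Expansion (\ref{expand}) offers two ways to reach a reducible polynomial. The first drops the remainder, and is accurate when $\ell$ is large.

\begin{lem}\label{l:drop}
In {\rm(\ref{expand})}, $f-a_0$ is reducible and $v_0(a_0)\ge w_i-w_i/\ell$.
\end{lem}

\prf The polynomial $\phi$ is a proper divisor of $f-a_0$. The integral roots of $a_0$ are the roots of a monic $g\in\Z_p[x]$ of degree below $m_i$, possibly $g=1$. The definition of $v_0$ gives $v(a_0(\alpha))-v_0(a_0)=v(g(\alpha))\le w_im_i/n$. Also $v(a_0(\alpha))\ge w_i$ by Lemma~\ref{l:exp}. \qed

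The second imitates the factorization of a difference of powers, and is accurate when $\ell$ is small.

\begin{lem}\label{l:const}
If $j$ is a multiple of $\ell=\ell_i$ and $w_{i-1}<j<w_i-3\ell$, then $f-p^j$ is reducible over $\Q_p$.
\end{lem}

\prf Put $g=f-p^j$ and let $h$ be a prime divisor of $\ell$. For $t\in\{1,\,1+p^2\}$ let $\chi_t=\phi^{\ell/h}-t\,p^{j/h}$, which is monic of degree $n/h$. A root $\delta$ of $\chi_t$ has $v(\phi(\delta))=j/\ell$. By Lemma~\ref{l:exp},
\[ v\big(a_s(\delta)\phi(\delta)^s\big)\ \ge\ j+(\ell-s)(w_i-j)/\ell\ >\ j+3\qquad(s<\ell). \]
So $g(\delta)$ differs from $p^j(t^h-1)$ by a term of valuation above $j+3$. It follows that $v(g(\delta))>j+3$ for $t=1$, and $v(g(\delta))=j+2+v(h)\le j+3$ for $t=1+p^2$.

Suppose $g$ is irreducible, with a root $\gamma$. Then (\ref{res}) gives
\[ v(\chi_{1+p^2}(\gamma))=\frac{j+2+v(h)}{h}<v(\chi_1(\gamma)). \]
Hence $\chi_1(\gamma)-\chi_{1+p^2}(\gamma)$ has valuation at most $j/h+3/2$. But this difference equals $p^{j/h+2}$. \qed

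\begin{thm}[Reducibility Distance Theorem]\label{t:dist}
Every monic irreducible $f\in\Z_p[x]$ of degree at least $2$ satisfies
\[ W-6\sqrt W\ \le\ \kappa(f)\ \le\ W . \]
If $W>36$, one of the reducible polynomials $g$ given by Lemmas {\rm\ref{l:drop}} and {\rm\ref{l:const}} has $v_0(f-g)\ge W-6\sqrt W$.
\end{thm}

\prf By Lemma~\ref{l:syl} and $\kappa(f)\ge0$, only the last assertion needs proof. Let $L=\sqrt{W/8}$, and let $I\ge0$ be the least index such that $\ell_i<L$ whenever $I<i\le J$. Lemma~\ref{l:exp} gives $\ell_{i+1}\le\ell_i/2$, so $\sum_{I<i\le J}\ell_i<2L$.

Suppose $w_i-w_{i-1}>4\ell_i$ for some $i>I$, and take the largest such $i$. The interval $[w_i-4\ell_i,\,w_i-3\ell_i)$ contains a multiple $j$ of $\ell_i$. Lemma~\ref{l:const} applies to it, and $j\ge W-4(\ell_i+\dots+\ell_J)>W-8L$.

Otherwise $w_I\ge W-8L>0$. Then $I\ge1$ and $\ell_I\ge L$. Lemma~\ref{l:drop} gives a perturbation of valuation at least $W-8L-W/L=W-\sqrt{32W}$. \qed

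\section{The two-staged factorization algorithm}

The first stage performs the Sylvester test and finds the nearby powers. The second stage tries both corrections.

\begin{itemize}
\item[] {\bf Algorithm {\sc NearFactor}}
\item {\bf Input:} a monic $f\in\Z[x]$ of degree $n\ge2$, a prime $p$, and $k\ge1$.
\item {\bf If} $f$ is reducible over $\Q_p$, output a factorization modulo $p^k$ and stop.
\item {\bf Stage 1.} For $d=1,\dots,n-1$, find a monic $g_d\in\Z[x]$ of degree $d$ and weight $W_d$. {\bf If} $W<k$, output ``irreducible modulo $p^k$'' and stop.
\item {\bf Stage 2.} Form $f-(f\bmod g_d)$ for $1\le d<n$, and $f-p^j$ for $1\le j\le W$. Among those that are reducible over $\Q_p$, choose $g$ with $v_0(f-g)$ largest.
\item {\bf Output} $k'=\min\{k,\,v_0(f-g)\}$ and a factorization of $g$ modulo $p^{k'}$.
\end{itemize}

\begin{thm}[Approximate Factorization Theorem]\label{t:alg}
Algorithm {\sc NearFactor} runs in expected time polynomial in $k$, $\log p$ and the size of $f$. It either reports correctly that $f$ is irreducible modulo $p^k$, or returns a nontrivial factorization of $f$ modulo $p^{k'}$ with $k'\ge k-6\sqrt k$.
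\end{thm}

\prf A report of irreducibility is correct by Lemma~\ref{l:syl}. If Stage 2 is reached, then $W\ge k$. The bound on $k'$ is trivial for $k\le36$. For $k>36$ it follows from Theorem~\ref{t:dist}, since $t-6\sqrt t$ increases for $t\ge9$.

By (\ref{bound}), $W$ is polynomially bounded, so Stage 2 makes polynomially many calls to (A). In Stage 1, $f$ is irreducible over $\Q_p$. The radical computed in (B) is therefore the only prime ideal $\mathfrak p$ above $p$. The existence of a monic $g\in\Z[x]$ of degree $d$ with $g(\alpha)\in\mathfrak p^s$ is a linear system over $\Z$. By (\ref{bound}) it suffices to try $s\le n(v(\disc f)+1)$. The largest feasible $s$ gives $g_d$, because $\Z$ is dense in $\Z_p$. \qed

\section{A hard problem over a finite field}\label{s:ff}

We turn to the lower bound. The prime $p$ is fixed from now on. Let $q=p^r$ with $r$ prime, let $\omega$ generate $\F_q^*$, and let $\tau$ be a root of $T^{q-1}-\omega$. Since $\tau^{q^i}=\omega^i\tau$, the field $\F=\F_q(\tau)$ has degree $q-1$ over $\F_q$. Put
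\[ V_j=\{c(\tau):\ c\in\F_q[T],\ \deg c\le j\}. \]

\begin{lem}\label{l:ff}
Fix $0<\varepsilon<1/2$. From an instance of {\sc positive one-in-three sat} one can compute in polynomial time a polynomially bounded $q$ as above, a cubic $H\in\F[Y]$, and integers $1\le j_1<j_2\le q/(8p^2)$ with $j_2-j_1\ge2q^{1-2\varepsilon}$, such that the following hold.
\begin{itemize}
\item[(i)] If the instance is satisfiable, some $y\in V_{j_1}$ has $H(y)\in V_{j_1}$ and $H'(y)\ne0$.
\item[(ii)] If it is not, no $y\in V_{j_2}$ has $H(y)\in V_{j_2}$.
\end{itemize}
\end{lem}

\prf {\em A linear system.} Let $S=\{0,1,\omega\}$, and note that $\omega\notin\F_p$. Take unknowns $\sigma_x,\sigma'_x\in S$ for each variable $x$, and $\sigma_C\in S$ for each triple $C=(x,y,z)$. Impose
\[ \sigma_x+\sigma_x'=1,\qquad \sigma_x+\omega\sigma_y=\sigma_C,\qquad \sigma_x+\sigma_y+\sigma_z=1 . \]
The first equation says that $\sigma_x\in\{0,1\}$. The second says that $\sigma_x$ and $\sigma_y$ are not both $1$. The third then says that exactly one of the three values is $1$. So the instance is satisfiable if and only if a system
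\begin{equation}\label{lin}
\sigma_1\bda_1+\dots+\sigma_N\bda_N=\bda_0,\qquad \bda_i\in\F_q^M,
\end{equation}
has a solution in $S^N$. The numbers $N$ and $M$ do not depend on $q$.

{\em Parameters.} Put
\[ D=\lfloor q/(24p^2N)\rfloor,\quad B=ND,\quad j_1=3B-D,\quad j_2=3B-M-1 . \]
The inequality $j_2-j_1=D-M-1\ge2q^{1-2\varepsilon}$ holds once $q$ exceeds a fixed polynomial in $N+M$. By Bertrand's postulate there is such a $q=p^r$, with $r$ prime, that is polynomially bounded. Then $\omega$ can be found by enumeration.

{\em Encoding by degrees.} For $\bda=(a_1,\dots,a_M)$ write $\langle\bda\rangle=\sum_s a_sT^{-s}$. All expansions below are in powers of $T^{-1}$. Choose distinct $t_1,\dots,t_N\in\F_q$, and let $b_i=(T-t_i)^D$ and $b=\prod b_i$. Let $A_i$ be the polynomial part of $b_i\langle\bda_i\rangle$, with its constant term changed so that $A_i(t_i)=1$. Then $A_i/b_i=\langle\bda_i\rangle+O(T^{-D})$. Put $R_i=A_ib/b_i$ and $R=R_1+\dots+R_N$, and let $R_0$ be the polynomial part of $b\langle\bda_0\rangle$. All of these have degree below $B$.

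For $\sigma\in S^N$ define $c_\sigma=\sum_{i\ge1}\sigma_iR_i-R_0$. Then
\[ c_\sigma/b=\Big\langle\sum\sigma_i\bda_i-\bda_0\Big\rangle+O(T^{-D}). \]
Hence $\deg c_\sigma\le B-D$ if $\sigma$ solves (\ref{lin}), and $\deg c_\sigma\ge B-M$ otherwise. Let
\[ P(T,Y)=\prod_{s\in S}(Y+R_0-sR),\qquad H(Y)=\frac{P(\tau,\,Y/\tau^{2B})}{b(\tau)} . \]
Let $c\in\F_q[T]$ have degree below $B$. Since $R(t_i)\neq0$, at most one of the three factors of $P(T,c)$ vanishes at $t_i$. Also $R\equiv R_i\pmod{b_i}$. By the Chinese remainder theorem, $b$ divides $P(T,c)$ if and only if $c=c_\sigma$ for some $\sigma\in S^N$.

{\em Proof of (i).} Let $\sigma$ solve (\ref{lin}), and take $y=\tau^{2B}c_\sigma(\tau)\in V_{j_1}$. The polynomial $P(T,c_\sigma)/b$ has degree below $2B\le j_1$, so $H(y)\in V_{j_1}$. The polynomial $(\partial P/\partial Y)(T,c_\sigma)$ is nonzero at $t_1$ and has degree below $q-1$. So it is nonzero at $\tau$, and $H'(y)\neq0$.

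{\em Proof of (ii).} Suppose $y=C(\tau)$ and $H(y)=d(\tau)$ for polynomials $C,d$ of degree at most $j_2$. Put $c=C/T^{2B}$. Then $T^{6B}\big(P(T,c)-bd\big)$ is a polynomial of degree below $10B<q-1$ that vanishes at $\tau$. Hence $P(T,c)=bd$. As $P$ is monic in $Y$, the rational function $c$ is integral over $\F_q[T]$, and so is a polynomial. Its degree is at most $B-M-1$. Therefore $c=c_\sigma$ for a solution $\sigma$ of (\ref{lin}). \qed

\section{Stratification of a wildly ramified neighborhood}\label{s:strat}

In this section $H\in\F[Y]$ is any cubic, and $j$ is an integer with $1\le j\le q/(8p^2)$. In particular $q\ge32$. Lift the minimal polynomial of $\omega$ over $\F_p$ to a monic $\psi\in\Z[z]$, and let $\zeta\in\overline{\Q}_p$ be a root of $\psi$. Then $L_0=\Q_p(\zeta)$ is unramified of degree $r$. Its ring of integers is $\cO=\Z_p[\zeta]$, and $\zeta$ reduces to $\omega$ in $\cO/p=\F_q$. Choose $\tilde H\in\Z[\zeta][T,Y]$, of degree at most $q-2$ in $T$ and $3$ in $Y$, that reduces to $H$ modulo $p$ when $T=\tau$. Put
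\[ e=p+1,\qquad k_0=q(q+1),\qquad \theta=\frac{x^e}{p},\qquad \eta=\frac{\theta^{q-1}-\zeta}{p^2}, \]
and define
\begin{equation}\label{F}
F(x)=p^{k_0}\big(\eta^q+x^2\eta^{q-1}+x\,\tilde H(\theta,\eta)\big).
\end{equation}
Here $p^{q+1}\eta$ is the monic polynomial $\phi=x^{e(q-1)}-\zeta p^{q-1}$. The first two terms of $F$ are $\phi^q$ and $p^{q+1}x^2\phi^{q-1}$. The polynomial $x\tilde H(\theta,\eta)$ has degree below $4e(q-1)$, and its denominators divide $p^{4q+1}$. Hence $F\in\Z[\zeta][x]$ is monic of degree $n=eq(q-1)$, and $F\equiv x^n\pmod p$.

Consider a neighbor $G=F-p^{k_0-j}u$, with $u\in\cO[x]$ of degree below $n$. Write $u=\sum_{a,b\ge0}u_{a,b}\,p^ax^b$, with digits $u_{a,b}$ from a set of representatives of $\F_q$ that contains $0$. Substituting $p=x^e/\theta$ gives
\begin{equation}\label{digits}
p^{-j}u=\sum_{i\ge-ej}x^i\Lambda_i(\theta),\qquad \Lambda_i(T)=\sum_{-i/e\,\le\, h\,\le\, j}u_{j-h,\;i+eh}\,T^h .
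\end{equation}
Since $e\ge3$, each $\Lambda_i$ with $i\le2$ is a polynomial of degree at most $j$.

For $1\le s\le ej$, we say that $G$ lies in {\em stratum $s$} if $\Lambda_{-s}$ is the first nonzero $\Lambda_i$. It lies in {\em stratum $0$}, the deepest one, if $\Lambda_i=0$ for all $i<0$. From $s\le ej\le3q/(16p)$ and $q\ge8p^2$ we get
\begin{equation}\label{srange}
s+2<\frac{q-1}{p-1}\qquad\mbox{and}\qquad s<\frac{q-5}{2}.
\end{equation}

Let $\gamma$ be a root of $G$, let $L=L_0(\gamma)$, and let $\mu=\ord\gamma$ in $L$. In Lemmas \ref{l:loc}, \ref{l:outer} and \ref{l:inner}, the letters $\theta$ and $\eta$ denote values at $\gamma$. Thus
\begin{equation}\label{root}
\eta^q+\gamma^2\eta^{q-1}+\gamma\tilde H(\theta,\eta)=p^{-j}u(\gamma).
\end{equation}

\begin{lem}\label{l:loc}
We have $\theta^{q-1}\equiv\zeta\pmod p$ and $v(\gamma)=1/e$. In stratum $s\ge1$, $\ord\eta=-s\mu/q$. In stratum $0$, $\eta$ is integral. If $\mu\ge q$, then $G$ is irreducible over $L_0$.
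\end{lem}

\prf Suppose $v(\eta)<0$. Each coefficient of $\tilde H(\theta,Y)$ then has valuation above $v(\eta)$. This is clear if $\theta$ is integral, and otherwise it follows from $v(\eta)=(q-1)v(\theta)-2$. So $v(\gamma\tilde H(\theta,\eta))>4v(\eta)$, and $\eta^q$ is the unique term of least valuation on the left of (\ref{root}). Therefore
\begin{equation}\label{dom}
q\,v(\eta)=v(p^{-j}u(\gamma))\ge-j\qquad\mbox{whenever } v(\eta)<0 .
\end{equation}
In all cases, then, $v(\eta)>-1$, and $\theta^{q-1}-\zeta=p^2\eta$ is divisible by $p$. So $\theta$ is a unit and $v(\gamma)=1/e$. We identify the residue of $\theta$ with $\tau$, which embeds $\F$ in the residue field of $L$.

The series (\ref{digits}) converges at $\gamma$. Since $j<q-1$, a nonz&#8203;ero $\Lambda_i$ with $i\le2$ takes a unit value at $\theta$. So the right side of (\ref{root}) has order $-s\mu$ in stratum $s\ge1$, and is integral in stratum $0$. The left side is integral if $\eta$ is. Together with (\ref{dom}), this proves the assertions on $\eta$.

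Finally, $L/L_0$ has ramification index $e\mu$ and residue degree at least $q-1$. If $\mu\ge q$, then $[L:L_0]\ge n$. \qed

The term $x^2\eta^{q-1}$ in (\ref{F}) is there to dispose of the strata $s\ge1$. It turns (\ref{root}) into an approximate Artin--Schreier equation in $1/\eta$, to which the next lemma applies.

\begin{lem}\label{l:AS}
Let $\Omega$ be an algebraic closure of $\F_q$, and let $s\ge1$ satisfy {\rm(\ref{srange})}. Let $\beta$ be $t^{-(2q+s)}$ times a unit of $\Omega[[t^{q-1}]]$. Then $Z^q-Z-\beta$ is irreducible over $\Omega((t))$.
\end{lem}

\prf The roots are the translates of one root $Z$ by $\F_q$, so the Galois group is a subgroup $\Gamma$ of $\F_q$. Suppose $\Gamma$ is proper. Then the trace to $\F_p$ vanishes on $c\Gamma$ for some $c\in\F_q^*$. The element $A=\sum_{i<r}(cZ)^{p^i}$ is fixed by $\Gamma$. So $A\in\Omega((t))$, and $A^p-A=c\beta$.

Let $A_0$ be the sum of those terms of $A$ whose exponents have the form $-(2q+s)p^h$ with $h\in\Z$. The corresponding part of $c\beta$ is $A_0^p-A_0$. It is nonzero, so it has at least two terms. The only other negative exponents that can occur in $\beta$ are $-(q+s+1)$ and $-(s+2)$. The ratio $(2q+s)/(q+s+1)$ lies strictly between $1$ and $2$. Hence $2q+s=p^h(s+2)$ for some $h\ge1$, that is,
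\[ 2(q-1)=(p^h-1)(s+2). \]
Here $h<r$, because $s+2\ge3$. As $r$ is prime, the integers $(p^h-1)/(p-1)$ and $(q-1)/(p-1)$ are coprime. So the latter divides $s+2$, contrary to (\ref{srange}). \qed

\begin{lem}\label{l:outer}
Every $G$ in a stratum $s\ge1$ is irreducible over $L_0$.
\end{lem}

\prf We show that $\mu\ge q$. Put $U=1/\eta$, which has order $\mu'=s\mu/q$. If $s=1$, then $q$ divides $\mu$. Let $s\ge2$. Then
\[ \ord\big(\gamma\tilde H(\theta,\eta)U^q\big)\ \ge\ \mu+(q-3)\mu'\ \ge\ 5\mu/2 . \]
Multiplying (\ref{root}) by $U^q$, we obtain
\[ 1+\gamma^2U\ \equiv\ (U^q\gamma^{-s})\big(\Lambda_{-s}(\theta)+\Lambda_{1-s}(\theta)\gamma+\Lambda_{2-s}(\theta)\gamma^2\big) \]
modulo the elements of order at least $5\mu/2$. This ideal contains $p$, whose order is $e\mu$.

We carry the congruence to characteristic $p$. Write $\gamma=\varpi^\mu\gamma_1$ and $U=\varpi^{\mu'}U_1$ with units $\gamma_1$ and $U_1$, so that $U^q\gamma^{-s}=U_1^q\gamma_1^{-s}$. Apply (\ref{close}), and lift the images of these units to $\tilde\gamma_1,\tilde U_1\in\Omega[[\varpi]]$. Put $X=\varpi^\mu\tilde\gamma_1$ and $\tilde U=\varpi^{\mu'}\tilde U_1$. The elements of $\cO$ map to constants. So does $\theta$, whose image is a root of the separable polynomial $T^{q-1}-\omega$. We conclude that
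\begin{equation}\label{charp}
\Lambda\tilde U^q-X^2\tilde U=1+\delta,\qquad \Lambda=X^{-s}(\lambda_0+\lambda_1X+\lambda_2X^2),
\end{equation}
in $\Omega((\varpi))$. Here $\lambda_i\in\Omega$, $\lambda_0\neq0$, and $\delta$ has order at least $5\mu/2$.

Adjoin $t$ with $t^{q-1}=X$. Since $\Omega((\varpi))$ has degree $\mu$ over $\Omega((X))$, the complete field $E=\Omega((\varpi))(t)$ has degree at most $\mu$ over $\Omega((t))$. By Hensel's lemma, $X^2/\Lambda=\rho^{q-1}$ for an element $\rho$ that is $t^{s+2}$ times a unit of $\Omega[[X]]$. With $Z=\tilde U/\rho$ and $\beta=1/(X^2\rho)$, equation (\ref{charp}) becomes
\[ Z^q-Z=\beta+\beta\delta . \]
The element $\beta$ has the form required in Lemma~\ref{l:AS}. Measured in powers of $t$, the order of $\beta\delta$ is at least $5(q-1)/2-(2q+s)$, which is positive by (\ref{srange}). By Hensel's lemma again, $\beta\delta=Z_0^q-Z_0$ for some $Z_0\in E$. Thus $E$ contains the root $Z-Z_0$ of an irreducible polynomial of degree $q$ over $\Omega((t))$, and $\mu\ge q$. \qed

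In the deepest stratum the leading term $\Lambda_0$ is absorbed into a $q$-th power, and the cubic $H$ appears at the next order.

\begin{lem}\label{l:inner}
If some $G$ in stratum $0$ is reducible over $L_0$, then $H(y)\in V_j$ for some $y\in V_j$.
\end{lem}

\prf Let $c(T)=\Lambda_0(T/\zeta)$. Modulo $p$ we have $c(\theta)^q\equiv c(\theta^q)\equiv c(\zeta\theta)=\Lambda_0(\theta)$. Since $\eta$ is integral and $\gamma^2$ divides $p$, equation (\ref{root}) gives
\[ (\eta-c(\theta))^q\ \equiv\ \gamma\big(\Lambda_1(\theta)-\tilde H(\theta,\eta)\big)\pmod{\gamma^2}. \]
So $\eta$ and $c(\theta)$ have the same residue $y$, and $y\in V_j$. The residue of $\Lambda_1(\theta)$ also lies in $V_j$. If $H(y)\notin V_j$, the right side has order exactly $\mu$. Then $q$ divides $\mu$, and $G$ is irreducible by Lemma~\ref{l:loc}. \qed

Conversely, such a $y$ provides a starting point for Newton's iteration.

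\begin{lem}\label{l:newton}
If $y\in V_j$, $H(y)\in V_j$ and $H'(y)\ne0$, then $F$ is reducible modulo $p^{k_0-j}$.
\end{lem}

\prf Choose $c,d\in\cO[T]$ of degree at most $j$ that reduce to $y$ and $H(y)$ at $T=\tau$. Then $u=p^j\big(c(\zeta x^e/p)+x\,d(x^e/p)\big)$ lies in $\cO[x]$ and has degree below $n$. Let $\pi$ be a root of $\phi$, and put $K=L_0(\pi)$ and $\theta_0=\pi^e/p$. Then $\theta_0^{q-1}=\zeta$, and $\pi^3$ divides $p$. Since $[K:L_0]\le e(q-1)<n$, it suffices to find a root of $G=F-p^{k_0-j}u$ in $K$.

The integer $e(q-1)$ is prime to $p$. So the binomial series
\[ \xi(Y)=(1+p^2Y/\zeta)^{1/(e(q-1))} \]
converges on $\cO_K$ and is congruent to $1$ modulo $p^2$. At $x=\pi\xi(Y)$ we have $\eta=Y$ and $\theta=\theta_0\xi(Y)^e$. Hence, as power series in $Y$,
\[ p^{-k_0}G(\pi\xi(Y))\equiv Y^q-c(\zeta\theta_0)+\pi\big(\tilde H(\theta_0,Y)-d(\theta_0)\big)+\pi^2Y^{q-1}\pmod p . \]
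The ring $\cO[\theta_0]/p$ is $\F$. So both $c(\theta_0)^q-c(\zeta\theta_0)$ and $\tilde H(\theta_0,c(\theta_0))-d(\theta_0)$ are divisible by $p$. Substitute $Y=c(\theta_0)+\pi z$ and divide by $\pi^2$. The result is a power series in $z$ over $\cO_K$, with coefficients tending to zero, whose reduction modulo $\pi$ is $H'(y)z+y^{q-1}$. The reduction has a simple root, and Hensel's lemma gives a zero $z\in\cO_K$. \qed

\begin{thm}[Stratification Theorem]\label{t:strat}
Let $1\le j\le q/(8p^2)$. If no $y\in V_j$ has $H(y)\in V_j$, then $\kappa_\cO(F)<k_0-j$. If some $y\in V_j$ has $H(y)\in V_j$ and $H'(y)\neq0$, then $\kappa_\cO(F)\ge k_0-j$.
\end{thm}

\prf In the first case every neighbor $G$ is irreducible by Lemmas \ref{l:outer} and \ref{l:inner}, and the criterion (\ref{ball}) applies. The second case is Lemma~\ref{l:newton}. \qed

\section{The main hardness theorem}

It remains to descend from $\cO$ to $\Z_p$. Let $\sigma$ run through the Galois group of $L_0/\Q_p$, and put
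\begin{equation}\label{norm}
f(x)=\prod_\sigma F^\sigma(x-\sigma\zeta).
\end{equation}
If the coefficients of $F$ are written as integer polynomials in $z=\zeta$, then $f$ is the resultant with respect to $z$ of $\psi(z)$ and $F(x-z)$. So $f$ is a monic polynomial in $\Z[x]$ of degree $rn$.

\begin{lem}\label{l:norm}
$\kappa(f)=\kappa_\cO(F)$.
\end{lem}

\prf Applying (\ref{norm}) to each factor turns a factorization of $F$ modulo $p^k$ into one of $f$. Conversely, let $f\equiv gh\pmod{p^k}$ with $k\ge1$ and with $g,h\in\Z_p[x]$ monic and nonconstant. Since $f\equiv\psi^n\pmod p$, both $g$ and $h$ reduce to positive powers of $\psi$.

By Hensel's lemma, a monic polynomial $a$ over $\cO/p^k$ is uniquely a product of monic polynomials $a_\omega a_*$, where $a_\omega$ reduces to a power of $x-\omega$ and the reduction of $a_*$ is nonzero at $\omega$. Uniqueness gives $f_\omega=g_\omega h_\omega$, and both factors are nonconstant. The numbers $\sigma\zeta$ are distinct modulo $p$, so $f_\omega=F(x-\zeta)$. Thus $F$ is reducible modulo $p^k$. \qed

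\begin{thm}[Factorization Hardness Theorem]\label{t:hard}
Fix any prime $p$. Given a dense monic $f\in\Z[x]$ and $k$ in unary, it is NP-complete to decide whether $f$ is reducible modulo $p^k$. Moreover, for every fixed $0<\varepsilon<1/2$, it is NP-hard under deterministic many-one reductions to distinguish
\[ \kappa(f)\ge k\qquad\mbox{from}\qquad \kappa(f)<k-k^{1/2-\varepsilon}. \]
\end{thm}

\prf A factorization modulo $p^k$ is a certificate of polynomial size, so the problem lies in NP. Given an instance of {\sc positive one-in-three sat}, compute $q$, $H$, $j_1$ and $j_2$ by Lemma~\ref{l:ff}. Form $F$ and $f$ by (\ref{F}) and (\ref{norm}), using lifts whose integer coefficients lie between $0$ and $p-1$. Put $k=k_0-j_1$. The degree of $f$, the length of its coefficients, the value of $k$ and the time spent are all polynomial in $q$.

Now apply Theorem~\ref{t:strat} and Lemma~\ref{l:norm}. If the instance is satisfiable, then $\kappa(f)\ge k$. If it is not, then
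\[ \kappa(f)\ <\ k_0-j_2\ \le\ k-2q^{1-2\varepsilon}\ \le\ k-k^{1/2-\varepsilon}, \]
because $k\le2q^2$. \qed

\begin{cor}
Fix a prime $p$ and $0<\varepsilon<1/2$. Unless $\mathrm{NP}=\mathrm{RP}$, Problem~{\rm\ref{prob}} has no randomized polynomial-time algorithm, and no algorithm satisfies Theorem~{\rm\ref{t:alg}} with $k^{1/2-\varepsilon}$ in place of $6\sqrt k$.
\end{cor}

\prf Run such an algorithm, with a polynomial time limit, on the instances of Theorem~\ref{t:hard}. Accept if it returns a valid factorization modulo $p^{k'}$ with $k'\ge k-k^{1/2-\varepsilon}$. Satisfiable instances are accepted with constant probability, and the others are never accepted. \qed

\noindent{\bf Remark on fixed exponents.} In our instances $p$ is fixed and $k$ grows with the degree. Theorem~\ref{t:hard} does not decide whether Problem~\ref{prob} can be solved in polynomial time for each fixed $k\ge5$, a question raised in \cite{CDS,DMS4}.

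\end{document}
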